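\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\dlg}{d_{\rm lg}}
\newcommand{\eps}{\varepsilon}
\newcommand{\gain}{\operatorname{gain}}

\title{Universality of random graph mixture models at bounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Block models are fitted to networks that no block model has generated. For dense graphs, the regularity lemma justifies this practice. We prove a counterpart for graphs of bounded average degree: all but a superexponentially small fraction of them are close, in the local-global distance, to a sample from a degree-constrained block model with boundedly many types. The fitted model therefore reproduces cuts, bisections and independent sets as well as motif counts. We deduce that sparse Erd\H os--R\'enyi graphs and stochastic block models satisfy a full large deviation principle in the local-global topology, a bounded-degree analogue of the Chatterjee--Varadhan theorem. The main step shows that, up to superexponentially rare exceptions, a graph contains every structure present in a uniformly random graph with the same local statistics.
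\end{abstract}

\section{Introduction}

Ambroise and Matias \cite{AM} showed that the connectivity parameters of an affiliation model can be estimated from edges and triads, and concluded that these small statistics capture its overall structure. Likelihood methods for block models with growing degrees were analysed soon afterwards \cite{CDP,BCCZ}. All these results assume that the model is true. In practice the prior question is whether a mixture with a few node types can capture the overall structure of the observed network at all.

For dense graphs it can. By the regularity lemma, every large graph has nearly the same cuts and subgraph densities as a sample from a block model with boundedly many groups \cite{Lov}. This is the basis of the nonparametric use of block models \cite{OW}, and of the large deviation principle of Chatterjee and Varadhan \cite{CV}.

For graphs with $O(n)$ edges the regularity lemma is vacuous. Bollob\'as and Riordan \cite{BR} asked which metrics and random models should replace the dense theory. Their coloured neighbourhood metric, developed in \cite{HLS} as the local-global distance, has become standard, but the matching models have been missing. Bordenave and Caputo \cite{BC} obtained large deviations for neighbourhood frequencies, which see neither cuts nor hidden communities. For global parameters even typical behaviour is delicate. Interpolation gives limits under convexity conditions \cite{BGT,Sal}, while local-global convergence of random regular graphs is posed as an open problem in \cite{HLS,BBS}.

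We show that block models with prescribed degrees are the matching models. They approximate all sparse graphs outside a superexponentially small set (Theorem~\ref{t1}), and they account for all large deviations of speed $n$ (Theorem~\ref{t2}). It is easy to build a block model that has all the structures of a given graph, by planting them. The difficulty is the converse, that the given graph has all the structures of the model. This is Theorem~\ref{t3}. The bounds are not effective, and we give no efficient fitting algorithm.

Section~\ref{s2} presents the model and the three theorems. Section~\ref{s3} states what we need about the entropy of hidden labels in a block model. Section~\ref{s4} explains the passage from block models to arbitrary graphs. All proofs are gathered in Section~\ref{s5}.

\section{Model and main results}\label{s2}

Fix $r\ge1$. Each node $v\in[n]$ has \emph{ports} $(v,i)$, $i\in\{\pm1,\dots,\pm r\}$, called out-ports when $i>0$ and in-ports otherwise. The index $j$ ranges over $1,\dots,r$. A \emph{wiring} $G$ consists of $r$ permutations $g_j$ of $[n]$, and its edges join $(v,j)$ to $(g_jv,-j)$. The edit distance $d(G,G')$ is the number of edges of $G$ not in $G'$, divided by $n$.

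An \emph{alphabet} is a finite set whose letters $a$ carry a value $a(i)$ at each port. A labelling $X$ of the nodes is \emph{consistent} on an edge if its two ports have the same value. In a \emph{labelled wiring} this holds on every edge. We say that $X'$ \emph{refines} $X$ if the letters and port values of $X$ are functions of those of $X'$. A law $p$ on the alphabet is \emph{balanced} if $a(j)$ and $a(-j)$ have the same law for each $j$. For such a law we define
\[
\textbf{Block model } B_n(p):\quad
\begin{array}{l}(G,X)\text{ is uniform among the labelled wirings}\\ \text{with $np(a)+O(1)$ nodes of each letter $a$.}\end{array}
\]
The counts are fixed by some rounding. This is possible because balanced vectors form a rational cone, with a dummy letter for $O(1)$ leftover nodes. Given $X$, the ports fall into \emph{classes}, by $j$ and by value, and the classes are matched by independent uniform bijections. This conditional law is the model \emph{fitted} to $(G,X)$.

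The \emph{observed graph} consists of the edges $\{v,g_jv\}$ for which $(j,X_v,X_{g_jv})$ belongs to a fixed list, without loops or repetitions. Every graph of maximal degree at most $r$ arises in this way: orient it, split it into $r$ partial bijections by K\"onig's theorem, complete them, and record at each port whether its edge is real.

For a graph $\mathsf G$, let $\mathsf G^{(k)}$ be obtained by deleting the edges at nodes of degree greater than $k$. Each $k$-colouring gives a law for the coloured ball of radius $k$ around a uniform node of $\mathsf G^{(k)}$. Let $\mathcal Q_k(\mathsf G)$ be the set of these laws. The \emph{local-global distance} is
\[
\dlg(\mathsf G,\mathsf G')=\sum_{k\ge1}2^{-k}d_{\rm H}\big(\mathcal Q_k(\mathsf G),\mathcal Q_k(\mathsf G')\big),
\]
where $d_{\rm H}$ is the Hausdorff distance for total variation. Its completion $\mathbb X$ is compact, and changing $o(n)$ edges moves a graph by $o(1)$. For bounded degrees this is the topology of \cite{BR,HLS}.

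\begin{theorem}\label{t1}
For all $c,C,\eps>0$ there is $Q$ such that the following holds for large $n$, outside a set of probability at most $e^{-Cn}$ under $G(n,c/n)$. After deletion of at most $\eps n$ edges, the graph $\mathsf G$ is the observed graph of a labelled wiring with at most $Q$ permutations and $Q$ letters. Moreover, a sample $\mathsf G^*$ from the model fitted to this wiring satisfies $\dlg(\mathsf G,\mathsf G^*)\le\eps$ with probability at least $1-\eps$.
\end{theorem}

Since $C$ is arbitrary, $G(n,c/n)$ serves only as a reference measure. If the data follow \emph{any} law at Kullback--Leibler divergence at most $C_0n$ from it, the exceptional set has probability at most $C_0/C+o(1)$. This covers bounded latent space kernels, regular graphs, exponential models with bounded change statistics, and their conditionings on events of probability $e^{-O(n)}$. Some exceptions are unavoidable: a disjoint union of triangles is far from every block model.

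When $p$ refines $p_0$, let $D(p|p_0)$ be the limiting divergence per node of the projection of $B_n(p)$ from the block model with the projected counts. Proposition~\ref{p1} shows that it exists and gives a formula for it.

\begin{theorem}\label{t2}
The observed graph of $B_n(p)$ converges in probability to a point $x_p\in\mathbb X$. The observed graph of $B_n(p_0)$ satisfies a large deviation principle in $\mathbb X$, with speed $n$ and rate function
\[
I(x)=\lim_{\eps\to0}\ \inf\{D(p|p_0):\ p\text{ refines }p_0,\ \dlg(x_p,x)<\eps\}.
\]
A large deviation principle in $\mathbb X$ with speed $n$ also holds for every stochastic block model with i.i.d.\ groups and edge probabilities $c_{q\ell}/n$, in particular for $G(n,c/n)$.
\end{theorem}

The third theorem needs some notation. A wiring is an action of the free group on $r$ generators, whose Cayley graph is the $2r$-regular tree, with root $o$. A \emph{process} $\nu$ is an invariant random consistent labelling of this tree. The \emph{empirical process} of $(G,X)$ is the labelling read from a uniform node. We write $X^R_v$ for the pattern read within distance $R\ge1$ of $v$. Its value at a port is the part shared with the pattern of the neighbour, and its law under $\nu$ is $\nu^R$.

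A \emph{test} is a free energy
\[
\Phi(G,X)=\frac1n\log\sum_{\sigma}e^{n\Psi(G,X,\sigma)}.
\]
Here $\sigma$ ranges over colourings by a fixed finite set, and $\Psi$ is a Lipschitz function of the empirical law of $(X,\sigma)^{R_0}$, for some $R_0$. A test is $L$-Lipschitz in the edit distance for some $L$. Multiplying $\Psi$ by a large constant approximates $\max_\sigma\Psi$. The value of the test on a uniformly random graph with local statistics $\nu$ is
\[
\Phi^*(\nu)=\limsup_{R\to\infty}\limsup_{n\to\infty}\E\,\Phi(B_n(\nu^R)).
\]

\begin{theorem}\label{t3}
For every process $\nu$, test $\Phi$ and $C,\eps>0$, there is a weak neighbourhood of $\nu$ such that, for large $n$, at most $n!^re^{-Cn}$ labelled wirings have their empirical process in this neighbourhood and satisfy $\Phi<\Phi^*(\nu)-\eps$.
\end{theorem}

Thus, at the exponential scale, hidden structure can add to what the local statistics predict but cannot remove any of it. For regular graphs the local statistics are fixed, and we obtain the following.

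\begin{corollary}\label{c1}
Let $\alpha(\mathsf G)$ be the independence number, the maximum cut, or minus the minimum bisection, divided by $n$. For the uniform $d$-regular graph, $\alpha$ converges in probability to a constant $\alpha_d$, and $n^{-1}\log\mathbb P(\alpha\le\alpha_d-\eps)\to-\infty$ for every $\eps>0$.
\end{corollary}

\section{Hidden labels in a block model}\label{s3}

For a balanced law $p$ and a process $\nu$, set
\[
F(p)=H(a)-\sum_jH(a(j)),\qquad f(\nu)=\lim_{R\to\infty}F(\nu^R).
\]
The limit is decreasing. It is Bowen's $f$-invariant \cite{Bow}; see also \cite{BC,BBS}. Let $\mu_p$ be the Markov process with marginal $p$, in which the two sides of each edge are independent given its value.

We need inference on the tree in an invariant random \emph{environment} $\omega$. It assigns to each node one of finitely many joint laws for a hidden letter $\sigma_v$ and a finite observation $O_v$. The laws of the port values agree across each edge, and given $\omega$ the labels form the corresponding Markov chain.

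A \emph{channel field} $\Pi$, jointly invariant with $\omega$, assigns to each directed edge a channel whose input is the value of the edge. We identify a channel with the law of its posterior, so that channels form a compact convex set. We write $\Pi\le\Pi'$ when each channel of $\Pi$ is a degradation of that of $\Pi'$. Density evolution $T$ assigns to the edge $u\to v$ the channel that outputs $O_u$ together with independent outputs of $\Pi$ on the other edges entering $u$. The \emph{Bethe entropy} is
\[
S(\Pi)=H\big(\sigma_o\mid O_o,(Y_i^{\rm in})_i\big)-\sum_jH\big(\sigma_o(j)\mid Y_j^{\rm in},Y_j^{\rm out}\big).
\]
Here $Y_i^{\rm in}$ and $Y_i^{\rm out}$ are conditionally independent outputs of the two channels at port $i$. Entropies on the tree are always conditional on the environment, including $\Pi$, and averaged over it. Both $T$ and $S$ are continuous, and $T$ is monotone.

\begin{proposition}\label{p1}
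Let $p$ refine $p_0$, with labels $\sigma$ and $X$ respectively. In $B_n(p)$, $n^{-1}H(\sigma|G,X)$ converges to the maximum $s$ of $S$ over deterministic fixed points of $T$, for the trivial environment and $O=X$. Hence $D(p|p_0)=s-F(p)+F(p_0)$.

Moreover, for each $\eta>0$ there are i.i.d.\ finite marks $U_v$ and a consistent labelling $\Lambda$ that refines $(X,U)$, is a finite-range function of $(\sigma,U)$, and whose law under $\mu_p$ satisfies
\[
F(\Lambda)\le F(p_0)+H(U_o)-D(p|p_0)+\eta.
\]
\end{proposition}

Formulas of this type were proved under a convexity condition in \cite{CKPZ}, and \cite{DM} represents the limit, if it exists, by an unspecified fixed point. We mainly use the second assertion, which says that a detectable hidden structure is certified by a counting bound.

A kernel $q$ from letters $a$ to pairs $(\sigma,O)$ is \emph{transparent} if the law of $\sigma(\pm j)$ given $a$ depends only on $j$ and the value $a(\pm j)$. Then $p\otimes q$ is balanced for every balanced $p$ on a refinement of the alphabet.

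\begin{proposition}\label{p2}
Let $q$ be a transparent kernel on an alphabet $\mathcal A$, and $\omega$ a process on $\mathcal A$. There is a number $s$ with the following property. Let $p_m$ be balanced laws on any refinements of $\mathcal A$, such that the $\mathcal A$-marginal of $\mu_{p_m}$ converges to $\omega$. Then the limit in $n$ of $n^{-1}H(\sigma|G,X,O)$ in $B_n(p_m\otimes q)$ converges to $s$.
\end{proposition}

So additional block structure does not change how detectable $\sigma$ is. The last result of this section says that an almost undetectable structure becomes almost unpredictable once a few edges are hidden.

\begin{proposition}\label{p3}
Fix $\delta,\gamma\in(0,1)$ and a finite set $\mathcal Z$. There is $\theta>0$ with the following property. Let $q$ be transparent, with $D(p\otimes q|p)\le\theta$, and let $z_v\in\mathcal Z$ be a function of $\sigma_v$. In $B_n(p\otimes q)$, hide each edge with probability $\delta$, and put each node in a set $P$ with probability $\theta$, all independently. Then, for large $n$,
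\[
H(z_P\mid P,X,\text{\rm visible edges})\ge\theta n\,\big(H(z_o|X_o)-\gamma\big).
\]
\end{proposition}

\section{Arbitrary graphs}\label{s4}

A \emph{family} $\cS$ is a sequence of sets $\cS_n$ of labelled wirings, with $n$ in an infinite set. We require that the letter frequencies converge uniformly to a law $p$ and that
\[
h(\cS)=\lim n^{-1}\log\big(|\cS_n|/n!^r\big)
\]
be finite. By pigeonhole and a diagonal argument, there is a subfamily with the same $h$ that has one count vector for each $n$, has $o(n)$ short cycles, and on which the empirical process and any given tests converge uniformly. We pass to it when needed, without mention.

The \emph{defect} $\Delta(\cS)=F(p)-h(\cS)\ge0$ measures how rare the family is in its block model. A family $\cS'$ is an \emph{$\eta$-refinement} of $\cS$ if its labels $X'$ refine $X$ and, for each $(G',X')\in\cS'$, there is $(G,X)\in\cS$ with $d(G,G')\le\eta+o(1)$. Let $\Delta^*(\cS)$ be the limit as $\eta\to0$ of the infimum of the defects of $\eta$-refinements, and set $\gain(\cS)=\Delta(\cS)-\Delta^*(\cS)$.

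The first result is an analogue for edge edits of Ornstein's finitely determined property \cite{Orn}.

\begin{proposition}\label{p4}
Let $\cS$ have frequencies $p$ and limit process $\nu$. There is a family $\cS'$ with limit process $\mu_p$ and $h(\cS')\ge h(\cS)$, whose members are obtained from members of $\cS$ by keeping the labels and moving at most $\sqrt{r(F(p)-f(\nu))}+o(1)$ in edit distance.
\end{proposition}

\begin{proposition}\label{p5}
Suppose in addition that the test $\Phi$ converges to $\varphi$ on $\cS$, and write $g=\gain(\cS)$. There is a family $\cT$ of coloured members $(G,X,\sigma)$ of $\cS$, with limit process $\lambda$ and $h(\cT)=h(\cS)+\varphi-\Psi(\lambda)$, such that:
\begin{itemize}
\item[i)] $\limsup_RD(\lambda^R|p)\le g$;
\item[ii)] $\liminf_n\E\,\Phi(B_n(p))\ge\varphi-g-3L\sqrt{rg}$, along all integers $n$;
\item[iii)] if $h(\cS)=f(\nu)$, then $D(\lambda^{R,R'}|\nu^{R'})\to0$ as $R\to\infty$, uniformly in $R'\ge R$, where $\lambda^{R,R'}$ is the law of $(\sigma^R,X^{R'})$.
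\end{itemize}
\end{proposition}

By ii), a family that cannot be compressed further has no more structure than its block model. To prove Theorem~\ref{t3} we turn this upper bound into a lower bound. We reveal a putative bad graph in boundedly many batches, each of them a block model given the past, and carry along a large set of candidate colourings. If planting a candidate in the next batch were detectable, too many candidates would survive. This is excluded by ii) and Proposition~\ref{p2}. Proposition~\ref{p3} keeps the survivors independent of whatever blocks the next batch uses.

\section{Proofs}\label{s5}

\subsection{Preliminaries}

\paragraph*{(P1) Counting.} By Stirling's formula there are $n!^re^{nF(p)+O(\log n)}$ labelled wirings with counts $np$. A consistent labelling by patterns is determined by the wiring and the central letters. Hence enlarging the patterns of some components of a labelling cannot increase $F$, and does not change $f$. The chain rule gives $F(\mu_p^R)=F(p)$. A first moment bound shows that wirings with $\eta n$ nodes on cycles of bounded length are superexponentially rare.

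\paragraph*{(P2) Couplings.} Deleting an out-port and an in-port from a uniform bijection, and joining their former partners, leaves it uniform. So the models fitted to two labellings that differ at $k$ nodes can be coupled to differ in at most $C_rk$ edges.

A law on wirings at divergence $\kappa n$ from a fitted model can be coupled with it so that $\E d\le3\sqrt{r\kappa}$. To see this, generate the bijections by independent random transpositions, each of which affects at most three edges. Then use Marton's inequality \cite{Mar}: a law at divergence $K$ from a product of $N$ factors can be coupled with it with at most $\sqrt{NK/2}$ expected disagreements. In particular, tests are concentrated under block models.

\paragraph*{(P3) Local limits.} The following operations preserve local convergence in probability of bounded-degree labelled graphs, with a new limit determined by the old one: adding independent marks; relabelling by a local rule; marking a uniform subset, of given limiting density, of a label class; adding a uniform bijection between two label classes. One checks this by exploring the neighbourhoods of two uniform nodes. In particular $B_n(p)$ converges locally to $\mu_p$.

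\paragraph*{(P4) Continuity.} Arrange labels $\sigma$ uniformly with given counts. Allow a label to declare some of its ports closed, and match the open ports uniformly and consistently. Let $\cO$ consist of the open edges and a function of each label. If two count vectors differ by $k$, the conditional entropies differ by $O(k\log n)$. This follows from the coupling in (P2) and
\[
H(\sigma|\cO)\le H(\sigma'|\cO')+H(\sigma|\sigma')+H(\cO'|\cO).
\]
Revealing the counts costs $O(\log n)$, so fluctuations of order $\sqrt n$ in them are negligible.

It follows that $|D(p|p_0)-D(p'|p_0)|$ tends to zero with the total variation distance between $p$ and $p'$, uniformly in $p_0$, if the hidden part of the label has a fixed alphabet. Indeed, in $B_n(p)$ reveal each node of letter $a$ with probability $1-(p\wedge p')(a)/p(a)$. Reveal each edge value $b$ with probability $1-p_j(b)/\max(p_j,p_j')(b)$, where $p_j$ is the port marginal. Close the ports whose values have become known in this way. The expected counts of the remaining nodes are symmetric in $p$ and $p'$, and the revealed information has small entropy.

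\subsection{Proofs for Section~\ref{s3}}

The following monotonicity is familiar from potential functions in coding theory \cite{KYMP}. A \emph{message} on a directed edge is an equivariant function of the environment and of the variables $(\sigma,O,U)$ in the half-tree behind the edge, where the $U_v$ are i.i.d. Messages define a channel field.

\begin{lemma}\label{l1}
a) If $\Pi\le T\Pi$ or $T\Pi\le\Pi$, then $T^k\Pi$ converges to a fixed point whose Bethe entropy is at least $S(\Pi)$.

b) Let $Z^0,Z^1,\dots$ be messages, each determining the previous one, and let $W$ be a finite-valued message. Suppose that, for $e$ leaving $u$, $Z_e^{k+1}$ is determined by $O_u,U_u,W_e$ and the messages $Z^k$ on the other edges entering $u$. Then $S(Z^k)\ge S(Z^0)-\sum_iH(W_i^{\rm out})$.
\end{lemma}

\begin{proof}
Let $Z$ be a degradation of $Z'$, and let $V$ be independent of $(Z,Z')$ given the edge value $b$. Then
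\[
I(b;Z'|Z,V)=I(b;Z'|Z)-I(V;Z'|Z),
\]
so this quantity decreases when $V$ becomes more informative.

Pass from one iterate to the next by updating one port index $i$ at a time. Replacing the incoming $Z$ by $Z'$ changes $S$ by
\[
I(b;Z'|Z,V)-I(b;Z'|Z,V').
\]
Here $V$ is the current output in the opposite direction, and $V'$ consists of $O_o,U_o$ and the other current incoming outputs. If $\Pi\le T\Pi$, then $V\le V'$ and the change is nonnegative. If $T\Pi\le\Pi$, then $V'\le V$ and the replacement goes from $Z'$ to $Z$, with the same conclusion. This proves a).

In b), $V$ is determined by $(V',W_i^{\rm out})$, so the change is at least $-I(W_i^{\rm out};Z'|Z,V')$. This loss is the decrease, at that update, of the entropy of $W_i^{\rm out}$ given $O_o,U_o$ and all incoming messages. The losses at port $i$ therefore sum to at most $H(W_i^{\rm out})$.
\end{proof}

The next lemma adapts the cavity argument of \cite{ASS,CKPZ}, with pinning as in \cite{Mon}.

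\begin{lemma}\label{l2}
In $B_n(p)$, let $O_v$ be a function of the label $\sigma_v$. Then $\limsup n^{-1}H(\sigma|G,O)\le S(\Pi)$ for some deterministic fixed point $\Pi$.
\end{lemma}

\begin{proof}
Pin each node, that is, reveal its label, with probability $1-e^{-s}$. Reveal the value of each out-port with probability $1-e^{-u}$. Let $A_n(s,u)$ be the resulting conditional entropy, and fix $\tau>0$. If $m=ne^\tau+O(1)$, then
\[
A_m(\tau,0)=A_n(0,\tau)+o(n).
\]
Indeed, in the first model discard the pinned nodes and close the ports facing them. In the second, close the edges with revealed values. Both leave about $n$ nodes, with each port closed with probability $1-e^{-\tau}$, so (P4) applies.

Choose $m$ along which $A_m(\tau,0)/m$ tends to its upper limit $a$. This number is within $O(\tau)$ of the quantity to be bounded, and
\[
A_n(0,\tau)-A_n(\tau,0)\ge\tau an-o(n).
\]
Now hide each edge with probability $\delta$, and increase $s$ by $t\in[0,n^{-1/2}]$. This changes $A_n$ by $O(\delta n)+o(n)$, because a hidden edge tells no more than its value. If $\cO$ denotes the data, the derivatives of the entropy in $s$ and $u$ are $-\sum_vH(\sigma_v|\cO)$ and $-\sum_{v,j}H(\sigma_v(j)|\cO)$. Integrating along $(t+x,\tau-x)$ gives, on average over $x\in[0,\tau]$ and $t$,
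\begin{equation}\label{cav}
\frac1n\sum_v\Big(H(\sigma_v|\cO)-\sum_jH(\sigma_v(j)|\cO)\Big)\ge a-O(\delta/\tau)-o(1).
\end{equation}
For any $k$ nodes, the $s$-derivative of $H(\sigma_{v_1},\dots,\sigma_{v_k}|\cO)$ is $-\sum_vI(\sigma_v;\sigma_{v_1},\dots,\sigma_{v_k}|\cO)$. This information, averaged over $v$ and $t$, is thus $O(kn^{-1/2})$. We may therefore fix $x,t$ so that \eqref{cav} holds and the labels of any fixed number of uniform nodes are asymptotically independent given $\cO$.

Let $\hat\Pi_i$ be the empirical law, over hidden ports of index $i$, of the posterior of the port value. Along a subsequence the pinning rates converge, and $\hat\Pi$ converges in law to a random family of channels $\Pi$.

Take a uniform node $v$, and let $\cO^v$ be the data with all edges at $v$ hidden. This amounts to conditioning on an event of probability at least $\delta^{2r}$, so asymptotic independence persists. Isolated nodes with equal observations are exchangeable. Hence the posterior of $\sigma_v$ given $\cO^v$ is asymptotically its law given its own observations. Given also $\sigma$, the partner of $(v,i)$ is uniform among the $(\delta+o(1))np_i(\sigma_v(i))$ hidden ports of the appropriate class. Relative to independent uniform hidden ports $e_i$, the partners thus have density
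\[
(1+o(1))\prod_i\frac{1\{e_i\text{ has value }\sigma_v(i)\}}{p_i(\sigma_v(i))}.
\]
By asymptotic independence and Bayes' formula, revealing some partners does not change the posteriors of further uniform ports. So $\hat\Pi$ has the same limit under $\cO^v$ and $\cO$. For the same reason, given $\hat\Pi$, the posterior at $v$ under $\cO$ is asymptotically that of a node receiving independent outputs of $\hat\Pi$, each erased with probability $\delta$.

When $(v,i)$ is hidden it is a uniform hidden port, so its posterior has law $\hat\Pi_i$. Thus $\Pi$ is almost surely a fixed point of the recursion with pins and erasures, and some realization attains the bound \eqref{cav}. Let $\delta\to0$, then $\tau\to0$, and use compactness.
\end{proof}

\begin{lemma}\label{l3}
Let $\Pi$ be a fixed point that is a function of $\omega$, and let $\eta>0$. There are i.i.d.\ finite marks $U$ and finite-valued messages $Z$, with finite range and depending on finitely many events of $\omega$, such that
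\begin{multline}\label{msg}
H\big(O_o,U_o,(Z_i^{\rm in},Z_i^{\rm out})_i\big)-\sum_jH(Z_j^{\rm in},Z_j^{\rm out})\\
\le H(U_o)+H(\sigma_o,O_o)-\sum_jH(\sigma_o(j))-S(\Pi)+\eta.
\end{multline}
\end{lemma}

\begin{proof}
We first make the fixed point endogenous, in the sense of \cite{AB}. Pin each node with probability $\theta$. By Lemma~\ref{l1}, the iterates of $\Pi$ increase to a fixed point $\Pi^\theta$, with Bethe entropy at least $S(\Pi)-O(\theta)$.

On a directed edge, let $Y^{(k)}$ be the posterior of its value given the observations in the first $k$ generations behind it and independent outputs of $\Pi^\theta$ entering generation $k$. Its law does not depend on $k$, and $\phi(\theta)=\E\|Y^{(k)}\|^2$ is nondecreasing in $\theta$. Let $Y^{(k),w}$ be the posterior when $\sigma_w$ is also revealed, and set
\[
\chi_k=\sum_{w\text{ in generation }k}\E\|Y^{(k)}-Y^{(k),w}\|^2.
\]
Adding pins only in the first $m$ generations gives
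\[
\phi(\theta+t)\ge\phi(\theta)+t\sum_{k\le m}\chi_k-O_m(t^2).
\]
Choose a small $\theta$ at which $\phi$ is differentiable for every port index. Then $\chi_k\to0$. From now on $O$ includes the pins. At the end their indicators are moved into $U$, which preserves \eqref{msg}.

Let $\bar Y^{(k)}$ be the mean of $Y^{(k)}$ given $\omega$ and $(\sigma,O)$ in the first $k$ generations. This is a bounded martingale. Since $Y^{(k),w}$ does not depend on the outputs entering $w$, the Efron--Stein inequality gives $\E\|Y^{(k)}-\bar Y^{(k)}\|^2\le\chi_k$. Thus $Y^{(k)}$ converges to a message $Y$, \emph{however the conditionally independent boundary outputs are generated}. This message has channel $\Pi^\theta$. Since Bayes' formula is continuous wherever its denominator is positive, $Y_e$ is determined by $O_u$ and the other messages $Y$ entering the tail $u$ of $e$.

Next we discretize. Partition the simplex finely, and let $C_e$ be the cell of $Y_e$, so that $I(b;Y_e|C_e)$ is small, $b$ being the edge value. Use a uniform variable $U_u$ to draw a sample from the law of $Y_e$ given $C_e$. Use it also to couple this sample maximally with a sample $Y_e'$ from the law of $Y_e$ given $(C_e,b)$. Put $W_e=*$ if they agree, and $W_e=b$ otherwise. By Pinsker's inequality, $H(W_e)$ is small.

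The $Y'_e$ are valid boundary outputs, and are determined by $(C_e,W_e,U_u)$. Hence $Y_e$ is determined by $O_u$ and the variables $(C,W,U,O)$ further behind $e$. Let $Z_e^\infty$ list all variables $(C,W,U,O)$ on $e$ and behind it. Apply Lemma~\ref{l1}b), starting from $Y$ and adjoining one generation at a time. This gives $S(Z^\infty)\ge S(\Pi^\theta)-\sum_iH(W_i^{\rm out})$.

Let $Z$ be $Z^\infty$ truncated at a large depth, with $U$ finely discretized. By martingale convergence $S(Z)$ is close to $S(Z^\infty)$. Likewise $e_0=H((Z_i^{\rm out})_i\mid O_o,U_o,(Z^{\rm in}_i)_i)$ is at most $\sum_iH(W_i^{\rm out})$ plus a small error. By conditional independence of the half-trees and invariance, the left side of \eqref{msg} equals
\[
H(U_o)+H(\sigma_o,O_o)-\sum_jH(\sigma_o(j))-S(Z)+e_0.
\]
Finally, approximate $Z$ in probability by functions of finite range and finite precision. The entropies in \eqref{msg} are continuous under this approximation. Including a finer discretization of $U_o$ adds at least as much to the right side as to the left.
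\end{proof}

\begin{proof}[Proof of Proposition~\ref{p1}]
Given a deterministic fixed point $\Pi$, let $\Lambda_v$ list $X_v,U_v$ and the messages of Lemma~\ref{l3} at $v$. Its port values consist of those of $X$ and the two messages on the edge. Then $F(\Lambda)\le H(U_o)+F(p)-S(\Pi)+\eta$.

In $B_n(p)$, (P1) and (P3) give $H(G,X,U)\le r\log n!+nF(\Lambda)+o(n)$. Subtracting this from $H(G,\sigma,U)$ yields $\liminf n^{-1}H(\sigma|G,X)\ge S(\Pi)-\eta$. Lemma~\ref{l2} gives the matching upper bound. The formula for $D$ follows from (P1), and a maximizing $\Pi$ gives the second assertion.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p2}]
Write $\cH_m$ for the limit in $n$ in the statement. We may assume that each edge is erased independently with a small positive probability, since this changes $\cH_m$ uniformly little. The erasure marks belong to both $\sigma_v$ and $O_v$. An erased port has a blank value, but the original letter remains part of $\sigma_v$. Let $s$ be the maximum of $S$ over all fixed points jointly invariant with $\omega$, which exists by compactness.

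\paragraph*{Upper bound.} Lemma~\ref{l2} gives a channel for each $X$-value of a port. Apply $T^k$ conditionally on the $X$-labels. By transparency the resulting channels form a measure-valued martingale in $k$. Its limit is a fixed point in the environment $\mu_{p_m}$, with the same Bethe entropy by multilinearity. Compactness gives $\limsup\cH_m\le s$.

\paragraph*{Lower bound for an adapted sequence.} Suppose that a fixed point $\Pi$ is a function of an extension of $\omega$. Suppose also that, for a generating sequence of finite factors of this extension, $p_m$ eventually refines each factor and approximates its law. Label the nodes by a large pattern of $X$, by $(O,U)$ and by the messages of Lemma~\ref{l3}. The value of $F$ for this labelling is $F(p_m)$ plus the left side of \eqref{msg}, up to $o(1)$. Counting as in the previous proof gives $\liminf\cH_m\ge S(\Pi)$. It therefore suffices to find a maximizer that is a function of $\omega$ alone.

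\paragraph*{Additional observations.} Write $s(W)$ for the maximum when extra observations $W$ are given. For conditionally independent $W'$ and $W''$,
\begin{equation}\label{super}
s(W')+s(W'')\le s+s(W',W'').
\end{equation}
Indeed, conditional entropies satisfy this inequality for finite $n$. Take a sequence adapted to a joining of the two maximizers on the left, and use the two bounds just proved.

Let $W_1,W_2,\dots$ be a dense sequence of binary channels with input $\sigma_v$. Let $J_l(\Pi)$ be the information that $W_l$ adds at $o$ to $O_o$ and the incoming outputs. We do not average it over the environment, so it is a random variable. Fix $k$, and apply each of $W_1,\dots,W_k$ at each node with probability $u$. Denote the new maximum by $s_u$, and a maximizer by $\Pi^u$. For the original recursion $T\Pi^u\le\Pi^u$, so Lemma~\ref{l1} gives
\[
s-s_u\ge u\,\E\sum_{l\le k}J_l(\Pi^u)-O(u^2).
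\]
Along a sequence $u\to0$, $\Pi^u$ converges in law to a maximizer $\Pi^{[k]}$ of the original problem.

Join $\Pi^{[k]}$ over $\omega$ with any other maximizer $\Pi$. Split the extra observations into those made where $J_l(\Pi)<J_l(\Pi^{[k]})$ and the others. Apply Lemma~\ref{l1} to $\Pi$ for the first group and to $\Pi^{[k]}$ for the second. With \eqref{super}, this gives
\[
s-s_u\le u\,\E\sum_{l\le k}\min\big(J_l(\Pi),J_l(\Pi^{[k]})\big)+O(u^2).
\]
Hence $J_l(\Pi^{[k]})\le J_l(\Pi)$ almost surely for $l\le k$. Taking for $\Pi$ a conditionally independent copy shows that $J_l(\Pi^{[k]})$ is a function of $\omega$. Taking $\Pi=\Pi^{[k']}$ shows that this function is the same for all $k\ge l$. A limit point as $k\to\infty$ is thus a maximizer all of whose $J_l$ are functions of $\omega$.

The $J_l$ determine the law of the posterior of $\sigma_o$. Its moments are obtained by differentiating at the constant Bernoulli$(1/3)$ channel, where no derivative of the binary entropy vanishes. On the event that a port is erased, this law determines the outgoing channel at that port. So the maximizer is a function of $\omega$.
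\end{proof}

\begin{proof}[Proof of Proposition~\ref{p3}]
Let $\cO_t$ consist of $X,P,z_P$ and the visible edges at hiding rate $t$. For a uniform node $v$, let $m(\cO_t)$ be the posterior law of $z_v$. Two quantities increase as $t$ decreases. One is $\E\|m\|^2\le1$. The other is the divergence from uniform of the visible edges given $(X,P,z_P)$, which is $O(\theta n)$.

Differentiating both, we find $t\in[\delta/2,\delta]$ with two properties. First,
\[
\E\sum_{e\text{ visible}}\|m(\cO_t)-m(\cO_t\setminus e)\|^2\le6/\delta.
\]
Second, given $\cO_t$, the partner of a uniform hidden port is within expected total variation $O(\sqrt\theta)$ of uniform on the hidden ports of its class.

Fix a large $k_0$. For some $k\le k_0$, the edges leaving the visible ball of radius $k$ around $v$ contribute at most $6/(\delta k_0)$ to the sum. Let $\cO^\circ$ be $\cO_t$ with these edges hidden. One recovers $\cO_t$ by visiting the outward ports on the boundary and revealing each partner with probability $1-t$.

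At each visit, the law of the current data and port has a density, bounded in terms of $k_0$ and $\delta$, with respect to that of $\cO_t$ and a uniform hidden port. So, given $\cO^\circ$, the outcomes of the visits are within $O(\sqrt\theta)$ of independent on average. The Efron--Stein inequality yields
\[
\E\|m(\cO_t)-m(\cO^\circ)\|^2\le6/(\delta k_0)+O(\sqrt\theta)+o(1),
\]
with constants depending only on $r,k_0,\delta$ and $\mathcal Z$.

In $\cO^\circ$ the ball is a connected component. By exchangeability of isomorphic components and (P3), $m(\cO^\circ)$ is asymptotically the corresponding conditional law on the tree. By transparency, this is the law of $z_v$ given $X_v$, unless the ball meets $P$.

Taking $k_0$ large and then $\theta$ small gives $H(z_v|\cO_t)\ge H(z_o|X_o)-\gamma$. The same holds with fewer edges and fewer pins. Integrating over the pinning rate concludes the proof.
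\end{proof}

\subsection{Proofs for Section~\ref{s4}}

\begin{proof}[Proof of Proposition~\ref{p4}]
Fix a radius $R$ and a large integer $J$. Give each edge an independent uniform index in $[J]$, and record it in the value of both ports. Treat the indices in increasing order.

The \emph{view} of a port of index $k$ is the pattern reached from its node in $2R$ steps along already treated edges. In a class of $m$ edges of index $k$, form the contingency table $N$ of the two views, and let $I(N)$ be its mutual information. Let $N^*$ be a rounding of the product table, with the same margins. Remove $(N-N^*)_+$ uniformly chosen edges from each cell, and rematch the freed ports uniformly subject to obtaining $N^*$. By Pinsker's inequality, this changes at most $m\sqrt{I(N)}+O(1)$ edges.

\paragraph*{Statistics.} Consider a tree pattern of diameter at most $2R$ whose edges have distinct indices. By construction, its frequency in the output factorizes across the edge of largest index. By induction it is asymptotically the Markov frequency. These patterns have Markov probability $1-O_R(1/J)$, so the $R$-statistics of the output approach those of $\mu_p$.

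\paragraph*{Size.} The permutations of ports that preserve views act transitively on the bijections with a given table. So one step maps the uniform law for $N$ to the uniform law for $N^*$. There are polynomially many tables, and $N^*$ is the most frequent up to a polynomial factor. Moreover, the views can be read from the output. Hence the transition probabilities into any output sum to $n^{O(1)}$, and $h$ does not decrease.

\paragraph*{Cost.} By (P3), $n^{-1}\sum mI(N)$ converges in probability to a constant $c$ that depends only on $\nu,R,J$. For a uniform consistent wiring, each bijection is uniform given the earlier ones, so $\E\exp(\sum mI(N))=n^{O(1)}$.

By (P1) and a diagonal argument over the models $B_n(\nu^{R'})$, there is a family with limit $\nu$ and $h=f(\nu)$. It has relative size $e^{-n(F(p)-f(\nu))+o(n)}$ in its block model. Therefore $c\le F(p)-f(\nu)$, and by Cauchy--Schwarz the edit distance is at most $\sqrt{rc}+o(1)$.

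We conclude by letting $J$ and $R$ grow slowly.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p5}]
Sort the colourings by their empirical process, at a slowly improving precision, and keep a class that dominates the partition function. Pigeonholing the members of $\cS$ by this class gives $\cT$.

Let $R\ge R_0$. Relabel $\cT$ either by $(X,\sigma)^R$ or by $(\sigma^R,X^{R'})$. Call the law of the new labels $p'$, and let $p_0'$ be $p$ in the first case and $\nu^{R'}$ in the second. Apply Proposition~\ref{p4}. By (P1), the edit distance is at most
\[
\rho=\sqrt{r(F(\lambda^R)-f(\lambda))},
\]
which tends to zero with $R$.

On the new wirings $\Phi\le\varphi+L\rho+o(1)$. Each of them therefore carries at most $\exp(n(\varphi-\Psi(\lambda)+L\rho+o(1)))$ of the colourings. So the family obtained by forgetting $\sigma$ has $h\ge h(\cS)-L\rho$.

The coloured wirings now converge to $\mu_{p'}$. We can thus add marks $U$ and apply the local rule of Proposition~\ref{p1}. This gives a $\rho$-refinement of $\cS$ with defect at most
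\[
F(p_0')-h(\cS)-D(p'|p_0')+L\rho+\eta,
\]
for any $\eta>0$. Assertion i) follows from the definition of the gain. Assertion iii) follows because defects are nonnegative.

The family $\cT$, relabelled by $R$-patterns, is itself a $0$-refinement of $\cS$. Hence $F(\lambda^R)-h(\cT)\ge\Delta(\cS)-g$, that is,
\[
F(\lambda^R)-F(p)+\Psi(\lambda)\ge\varphi-g.
\]
In $B_n(\lambda^R)$ we have $H(\sigma|G,X)\ge n(F(\lambda^R)-F(p))-o(n)$, so $\E\Phi\ge\varphi-g-o(1)$. By i) and (P2), this model can be coupled with $B_n(p)$ at expected distance $3\sqrt{rg}+o_R(1)$. This proves ii).
\end{proof}

\subsection{Proof of Theorem~\ref{t3}}

By a diagonal argument it suffices to consider a family $\cS_0$, with labels $\xi$ and limit process $\nu$, on which $\Phi$ converges to some $a$. We must show that $a\ge\Phi^*(\nu)$.

\paragraph*{The target process.}
A diagonal choice of typical samples from the models $B_n(\nu^R)$ gives another family, with limit $\nu$, with $h=f(\nu)$, and with $\Phi\to\Phi^*(\nu)$. Proposition~\ref{p5} yields a process $\lambda$ of $(\xi,\sigma)$ for which $f_*=f(\lambda)-f(\nu)$ satisfies
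\begin{equation}\label{target}
f_*+\Psi(\lambda)\ge\Phi^*(\nu).
\end{equation}
By iii) and (P1), there are positive $\eps_R\to0$ such that, for all $R'\ge R$,
\begin{equation}\label{eR}
D(\lambda^{R,R'}|\nu^{R'})\le\eps_R,\qquad|F(\lambda^{R,R'})-F(\nu^{R'})-f_*|\le\eps_R.
\end{equation}
These facts do not involve $n$.

Mark the edges independently with a small probability $\delta$. Let $\xi^*$ be the pattern of $\xi$ and the marks at a radius $R^*$, which will be chosen last. On $[n]$ we fix a labelling $\xi^*$ whose frequencies converge to the law of this pattern.

Let $\cC_R$ be the alphabet of $R$-patterns of $\sigma$, and $\kappa_R$ the law of $\sigma^R_o$ given $\xi_o^*$ under $\lambda$. For an out-port $e$, let $h_R(e)$ be the entropy of the corresponding value of $\sigma^R$, given the $\xi^*$-value at $e$. A \emph{partial wiring} $E$ is a set of unmarked edges with disjoint ports, consistent with $\xi^*$. Put
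\[
b_R(E)=f_*+\frac1n\sum_{e\text{ not used by }E}h_R(e).
\]
For $c\in\cC_R^n$ and a labelling $X$ that determines $\xi^*$, the \emph{bias} of $c$ along $X$ is the total variation distance between two laws: the empirical law of $(X_v,c_v)$, and the empirical law of $X_v$ followed by $\kappa_R$.

Call $E$ \emph{$(R,\eta)$-good} if there is a random $c\in\cC_R^n$ such that:
\begin{itemize}
\item $c$ is always inconsistent on at most $\eta n$ edges of $E$;
\item every value of $c$ has probability at most $e^{-nb_R(E)+\eta n}$;
\item the expected bias is at most $\eta$ along every $X$ with at most $\log n$ letters.
\end{itemize}

\paragraph*{Two estimates.}
Below, $o_\eta(1)$ tends to zero with $\eta$ after $n\to\infty$. Its rate may depend on $R$, but not on $X$ or $R^*$, provided that $R^*$ is large in terms of $R$ and $\eta$.

(E1) \emph{Let $c$ have bias at most $\eta$ along $X$, and match some classes of $X$ uniformly. Let $w$ be the sum of $h_R$ over their out-ports. The probability of at most $sn$ inconsistent edges is at most $e^{-w+o_{\eta+s}(1)n}$. It is at least $e^{-w-o_\eta(1)n}$ if $s\ge10r\eta$.}

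Indeed, by martingale convergence, the laws of a port value given $\xi_o^*$ and given the $\xi^*$-value at that port are close on average. So in each class both sides carry nearly the same distribution of values, with entropy close to $h_R$. The estimate then follows from Stirling's formula.

(E2) \emph{Let $R_1\le R$, and suppose that the ports not used by $E$ form classes of $X$. Consider the $c$ with bias at most $\eta$ and at most $\eta n$ inconsistent edges in $E$. At most $\exp(n(b_R(E)-b_{R_1}(E)+o_\eta(1)))$ of them have a given restriction $z$ to radius $R_1$.}

To see this, complete $E$ uniformly. If $c$ is nearly consistent on the completion, so is $z$. Given $z$ and the completion, $c_v$ is determined unless $v$ is within distance $R$ of an inconsistent edge. So a completion admits at most $e^{o_\eta(1)n}$ such $c$. Now take expectations and use (E1) for $c$ and for $z$.

\paragraph*{An almost undetectable planted model.}
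Fix $R_1$ and a small $\gamma>0$, and take $\theta$ from Proposition~\ref{p3} with $\mathcal Z=\cC_{R_1}$. Let $R\ge R_1$ satisfy $2\eps_R\le\gamma\theta$. Write $z$ for the restriction of $c$ to radius $R_1$, and $H_1=H(z_o|\xi_o^*)$.

Given $X$, consider the triple formed by the unmarked edges, the pinned set $P$ and $z_P$. Let $\ell$ be its log-density with respect to uniform edges, a Bernoulli$(\theta)$ set, and counting measure. We allow the port values of $c$ to be overwritten, and we leave them blank on marked edges.

We claim the following for any $\eta>0$, once $R^*$ is large. For every balanced law $p_X$ refining the law of $\xi^*$, there is a balanced law $p^+$ of $(X_v,c_v,1_{v\in P})$, within $\eta$ of $p_X\otimes\kappa_R\otimes{\rm Bernoulli}(\theta)$, such that
\begin{equation}\label{quiet}
\E\ell\le-\theta n(H_1-3\gamma)\quad\text{in }B_n(p^+),\text{ for large }n.
\end{equation}

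Take $R'$ large, and draw $c$ from its law given $\xi^{R'}$. Overwrite each port value, by a maximal coupling, so that it has its law given the $\xi^{R'}$-value of that port. This defines a transparent kernel $q$. By martingale convergence, $\nu^{R''}\otimes q$ is as close as we wish to $\lambda^{R,R''}$, uniformly in $R''\ge R'$. So (P4) and \eqref{eR} give $D(\nu^{R''}\otimes q|\nu^{R''})\le\gamma\theta$.

When $X$ is $\xi^{R''}$ with independent marks, Proposition~\ref{p3} now gives \eqref{quiet} with $5\gamma/2$ in place of $3\gamma$. By (P1), $\E\ell/n$ differs from the conditional entropy per node of $c$ by a constant that depends only on $q$ and its input law. Proposition~\ref{p2} therefore extends \eqref{quiet} to all $p_X$ when $R^*$ is large.

\paragraph*{One move.}
A \emph{move of size $K$} from $E$ chooses at most $K$ disjoint pairs of equally large sets of unused unmarked ports, each pair inside a class of $\xi^*$. It matches each pair uniformly, producing a set of edges $M$.

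\begin{lemma}\label{l4}
For all $(R_1,\eta_1)$ there is $(R,\eta)$ such that the following holds for large $R^*$ and every $K$. Call a pair $(E,\text{move})$ \emph{bad} if $E$ is $(R,\eta)$-good but $E\cup M$ fails to be $(R_1,\eta_1)$-good with probability greater than $\eta_1$. Label the nodes by $\xi^*$ and by the role of each port in the pair, and complete $E$ in all consistent ways. Then the bad pairs give at most $n!^re^{-Cn}$ labelled wirings, for every $C$ and large $n$.
\end{lemma}

\begin{proof}
We choose constants in the following order: $\gamma\ll\eta_1^4$; then $\theta$ as above; $R_2\ge R_1$ with $\eps_{R_2}\le\gamma\theta$; a large $\beta$; $R\ge R_2$ with $\beta\sqrt{\eps_R}\ll\gamma\theta$; and a small $\eta$.

Suppose that the bad pairs give a family $\cS$. Choose $\zeta\le\eta$ such that all $2\zeta$-refinements of $\cS$ have defect at least $\Delta^*(\cS)-\eta$. Choose a $\zeta$-refinement $\cS'$, with labels $X$ of law $p_X$, and with defect at most $\Delta^*(\cS)+\eta$.

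We may assume that $X$ does not refine the values of the unused ports, and that $\cS'$ contains all completions of its partial wirings $E'$. Indeed, coarsening these values and adding all completions increases $h$ at least as much as $F$. To each $(E',X)$ we attach a nearby bad pair and its random $c$. We condition $c$ on having bias at most $\sqrt\eta$ along $X$.

Now draw $(E',X)$ uniformly, then $c$, and then an independent Bernoulli$(\theta)$ set $P$. Match the ports of the move uniformly, conditionally on $c$ having at most $10r\sqrt\eta\,n$ inconsistent edges there. Do the same for the remaining unmarked ports, and match the marked ports uniformly. We call this the \emph{planted law}. Let $\ell'$ be the analogue of $\ell$ under this law, for the new edges and given $(E',X)$. Write $\bar b_R$ for the value of $b_R$ when all unmarked ports are used.

\emph{An auxiliary test.} For $c'\in\cC_{R_2}^n$, let ${\rm pen}(c')$ be the sum of three terms: the number of inconsistent unmarked edges, the number of nodes of $P$ where $c'$ disagrees with $z$, and $n$ times the bias along $X$. Set
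\[
\Phi'=\frac1n\log\sum_{c'}e^{-\beta\,{\rm pen}(c')}.
\]
This test is $\beta$-Lipschitz, whatever the alphabet of $X$. By (E1) and \eqref{eR}, for $\beta$ large the integral of $e^{n\Phi'}$ against the reference measure is at most $\exp(n(\bar b_{R_2}+2\gamma\theta))$. The Gibbs inequality and \eqref{quiet} then give
\begin{equation}\label{up}
\E\,\Phi'(B_n(p^+))\le\bar b_{R_2}-\theta(H_1-5\gamma).
\end{equation}

\emph{Upper bound under the planted law.} By (E1), each typical outcome has probability at most
\[
|\cS_n'|^{-1}\exp\big(-n(\bar b_R+H({\rm Bernoulli}(\theta))-o_\eta(1))\big).
\]
Label the outcome by $(X,c,1_P)$, with blank values of $c$ on inconsistent edges. The frequencies are within $o_\eta(1)$ of $p^+$. By \eqref{eR}, their value of $F$ is at most $F(p_X)+\bar b_R+H({\rm Bernoulli}(\theta))+\eps_R+o_\eta(1)$.

Any event whose probability is bounded below thus yields a $\zeta$-refinement of $\cS$ with defect at most $\Delta(\cS')+\eps_R+o_\eta(1)$. By the choice of $\zeta$ and $\cS'$, its gain is at most $2\eps_R$. Apply Proposition~\ref{p5}ii) to it, followed by (P2) and \eqref{up}. We obtain that, with planted probability tending to one,
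\[
\Phi'\le\bar b_{R_2}-\theta(H_1-6\gamma).
\]

\emph{Lower bound.} By (E1), each $c$ compatible with the data contributes at most $e^{-n(\bar b_R-o_\eta(1))}$ to $e^{\ell'}$. By (E2), these $c$ have at least $\exp(\ell'+n(\bar b_{R_2}-o_\eta(1)))$ distinct restrictions $c'$, each with penalty $o_\eta(1)n$. Hence
\[
\Phi'\ge\ell'/n+\bar b_{R_2}-\gamma\theta.
\]
Since $\ell'\le O(n)$ always, the two bounds give $\E\ell'\le-\theta n(H_1-8\gamma)$ for large $n$.

\emph{Conclusion.} The mean $\E\ell'$ is the divergence from uniform of the new edges, minus the entropy of $z_P$ given everything else observed. This entropy is at most $\theta n(H_1+\gamma)$ for every value of $(E',X)$ and of the new edges, because $c$ has small bias. So the divergence is $O(\gamma\theta n)$, and the entropy is at least $\theta n(H_1-O(\gamma))$. Both facts persist if $M$ is the only set of new edges observed.

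By Markov's inequality, there is a pair $(E',X)$ for which the divergence of $M$ is $O(\gamma\theta n)$, and for which an event $\mathcal M$ has planted probability at least $1/2$. On $\mathcal M$, the density of $M$ is at least $e^{-\eta n}$, and the posterior of $z$ given $M$ satisfies $H(z_P|P)\ge\theta n(H_1-O(\gamma))$.

For $M\in\mathcal M$, we check the three conditions for this posterior.
\begin{itemize}
\item It is inconsistent on $o_\eta(1)n$ edges of $E\cup M$.
\item By (E1) and (E2), its atoms are at most $\exp(-n(b_{R_1}(E\cup M)-o_\eta(1)))$.
\item Let $X'$ determine $\xi^*$ and have at most $\log n$ letters. Counting types gives $H(z_P|P)\le\theta n\,\E\hat H(z|X')+o(n)$, where $\hat H$ is the empirical conditional entropy. So the empirical information between $z$ and $X'$ given $\xi^*$ has mean $O(\gamma)$. By Pinsker's inequality, the expected bias is $O(\sqrt\gamma)+o_\eta(1)$.
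\end{itemize}
The planted law conditioned on $\mathcal M$ has divergence $O(\gamma n)$. By (P2), a uniform $M$ is within $\eta_1n/2$ edges of $\mathcal M$ with probability at least $1-\eta_1$. In that case $E\cup M$ is $(R_1,\eta_1)$-good, which contradicts the badness of the pair.
\end{proof}

\paragraph*{Decomposition into moves.}
Add typical marks to the members of $\cS_0$. For a constant $C$ that does not depend on $\delta$ or $R^*$, we can then choose the labelling $\xi^*$ so that a fraction at least $e^{-Cn}$ of its consistent wirings have $\Phi\le a+o(1)$. Fix $\eps>0$ and $t=C/\eps$. Tilt the uniform law on these wirings by $e^{-tn\Phi}$. Under the tilted law,
\begin{equation}\label{tilt}
\E\Phi\le a+\eps+o(1).
\end{equation}
We approximate this law by boundedly many moves, in the spirit of the low-complexity decompositions of \cite{Eld}.

Reveal the edges of the tilted wiring $G$ in uniformly random order. Split the first $(1-\delta)rn$ of them into $J$ batches of size $m$. Let $e$ be an unused out-port, and $e'$ one of the $N$ unused in-ports of its class. Let $G^{ee'}$ be obtained by the switching that joins them. Each wiring containing $ee'$ arises from exactly $N$ wirings, so
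\begin{equation}\label{switch}
N\,\mathbb P(ee'\in G\mid\text{past})=\E\big[e^{-tn(\Phi(G^{ee'})-\Phi(G))}\mid\text{past}\big]\in[e^{-2tL},e^{2tL}].
\end{equation}
By exchangeability, the entropy of the next edge given the past is nonincreasing. By \eqref{switch}, its total decrease is at most $2tL+2\log(1/\delta)$.

Compare each batch with $m$ independent draws from the conditional law of its first edge. The divergences sum to at most $m(2tL+2\log(1/\delta))$. By Marton's inequality, the batches can be coupled with these draws with $O(n/\sqrt J)$ disagreements in total, uniformly in $R^*$.

The ratio $e^{n(\Phi(G^{ee'})-\Phi(G))}$ is a Gibbs average over $\sigma$ of a function bounded above and below. For all but $O(n)$ pairs, this function depends on $e'$ only through its coloured neighbourhood of a bounded radius. Replace this average, and the average over $G$ in \eqref{switch}, by a large fixed number of samples. This approximates \eqref{switch} in mean square by a function that depends on $e'$ only through a partition with boundedly many blocks. So, at an arbitrarily small further cost, we may take the in-port of each draw to be uniform in its block.

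We build $E$ batch by batch, keeping the coupled wiring $G$ as a hidden variable. We drop the draws that are marked, that share a port with another draw, or that use a port already in $E$. There are $O(n/(\delta J))$ collisions in expectation, and each wrong edge blocks at most two correct ones. Conditionally on the history and on the retained ports, the retained edges form uniform bijections within blocks. Each batch is therefore a move.

For $\delta$ small and then $J$ large, both independent of $R^*$, the final $E$ differs from $G$ in at most $\eps n$ edges with probability at least $1-\eps$.

\paragraph*{End of the proof.}
Starting from $(R_0,\eps/J)$, apply Lemma~\ref{l4} backwards $J$ times, keeping every $\eta$ below $\eps/J$. Then choose $R^*$.

The empty partial wiring is good for the pair obtained last. To see this, draw the $c_v$ independently from $\kappa_R$, condition on typical frequencies, and use
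\[
F(\lambda^{R,R^*})-F(\nu^{R^*})\ge f(\lambda)-F(\nu^{R^*})\longrightarrow f_*.
\]
There are $e^{O(n)}$ possible sequences of moves, so our construction produces any given $E$ with probability at most $e^{O(n)}n^{-|E|}$. By Lemma~\ref{l4}, it meets a bad pair with probability $o(1)$. Thus the final $E$ is $(R_0,\eps)$-good with probability at least $1-\eps-o(1)$.

In that case, if $E$ is also close to $G$, there are $e^{n(f_*-o_\eps(1))}$ labellings $c$ with bias $o_\eps(1)$ and $O(\eps n)$ inconsistent edges in $G$. Their central letters give $e^{n(f_*-o_\eps(1))}$ distinct colourings $\sigma$, each with $\Psi\ge\Psi(\lambda)-o_\eps(1)$. By \eqref{target}, $\E\Phi\ge\Phi^*(\nu)-o_\eps(1)$. Comparing with \eqref{tilt} and letting $\eps\to0$ gives $a\ge\Phi^*(\nu)$. \qed

\subsection{Proofs of Theorems~\ref{t1} and \ref{t2} and of Corollary~\ref{c1}}

\paragraph*{From tests to the local-global distance.}
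Fix $k$ and a law $\mu$ on coloured balls. Let $\Psi$ be $-\beta$ times the distance from the ball statistics of $\sigma$ to $\mu$. On wirings with few short cycles, $-\Phi/\beta$ is within $(\log k)/\beta+o(1)$ of the distance from $\mu$ to $\mathcal Q_k$. Thus finitely many tests determine the position in $\mathbb X$ to any given accuracy.

Typical samples of $B_n(p)$ along any subsequence form a family of defect zero. By Proposition~\ref{p5}ii) and concentration, every test converges in probability under $B_n(p)$. This proves that $x_p$ exists.

As in \cite{HLS}, call a labelling an \emph{$\eps$-net} if it lists colourings whose statistics are $\eps$-dense in $\mathcal Q_k$, for every $k\le1/\eps$. Every graph has one over an alphabet that depends only on $\eps$.

Suppose that the labels of a family contain $\eps$-nets, and that its limit process is $\nu$. For large $R$, the model $B_n(\nu^R)$ reproduces the statistics of the listed colourings. Conversely, Theorem~\ref{t3} applied to the tests above shows that the members of the family approximately reproduce every colouring of $B_n(\nu^R)$. Therefore
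\begin{equation}\label{net}
\text{the members are within $O(\eps)$ of $x_{\nu^R}$, for large $R$ and then large $n$.}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t1}]
Fix $\eta>0$. A union bound shows that, outside an event of probability $e^{-(C+1)n}$, the graph has $O(n)$ edges and every set of $sn$ nodes meets at most $\eta n$ edges, provided that $s$ is small. So $\mathsf G^{(r)}$ differs from $\mathsf G$ in at most $\eta n$ edges, for a large fixed $r$.

A given graph with $m$ edges is contained in $\mathsf G$ with probability $(c/n)^m$. It therefore suffices to show that, for any $C'$ and some $Q$, the sum of $n^{-m}$ over the exceptional graphs of maximal degree at most $r$ is at most $e^{-C'n}$.

Suppose not. Then this fails along a subsequence, with $Q\to\infty$. A graph with $m$ edges has at least $n!^rn^{-m}$ representations as a labelled wiring. Adding nets to the labels, we obtain a family of exceptional graphs. By \eqref{net} and (P2), the labelling by $R$-patterns has the required property, for a fixed $R$. This is a contradiction.
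\end{proof}

\begin{proof}[Proof of Theorem~\ref{t2}]
We allow any sequence of counts whose frequencies converge to $p_0$. If $p$ refines $p_0$, the projection of $B_n(p)$ has divergence $nD(p|p_0)+o(n)$ and concentrates near $x_p$. With (P2), every ball around $x_p$ thus has probability at least $e^{-nD(p|p_0)-o(n)}$. This is the lower bound.

Conversely, suppose that the ball of radius $\eps$ around $x$ has probability $e^{-nJ+o(n)}$ along a subsequence, with $J$ finite. This event is a family of defect $J$. Choose $\eps$-nets for its members, and pass to a subfamily on which their statistics converge. Apply Proposition~\ref{p5} with $\Psi$ equal to $-\beta$ times the distance to these statistics, at a large radius.

For large $\beta$, the colourings of $\cT$ are $2\eps$-nets. By \eqref{net}, $x_{\lambda^R}$ is within $O(\eps)$ of $x$. By Proposition~\ref{p5}i), $D(\lambda^R|p_0)\le J+\eps$ for large $R$. This is the upper bound for small balls, which suffices since $\mathbb X$ is compact.

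For the last assertion, recall that a large deviation principle on a compact metric space is equivalent to
\begin{equation}\label{balls}
\liminf n^{-1}\log\mathbb P(\dlg(\mathsf G,x)<\eps')\ge\limsup n^{-1}\log\mathbb P(\dlg(\mathsf G,x)<\eps)
\end{equation}
for all $x$ and all $\eps<\eps'$; see \cite[Section 4.1]{DZ}. By the first part and Sanov's theorem, \eqref{balls} holds for uniform wirings with i.i.d.\ labels. Use these labels to give each node its group, and to retain an edge between groups $q$ and $\ell$ with probability $c_{q\ell}/(2r)$.

We compare this graph with the stochastic block model. Let $\bar c=\max c_{q\ell}$. Give each out-port a Poisson number of candidate edges, with mean $\bar c/(2r)$ and independent uniform partners, and retain each with probability $c_{q\ell}/\bar c$. This gives the edge probabilities $1-e^{-c_{q\ell}/n}$, which are exponentially equivalent to the required ones in edit distance.

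The uniform wiring is obtained by keeping one candidate per port and redrawing repeated partners. Outside an event of probability $e^{-Cn}$, there are at most $C'n$ candidates, and each collides with an earlier one with probability at most $2C'/r$. So more than $\eta n$ collisions occur with probability at most $2^{C'n}(2C'/r)^{\eta n}$. Letting $r\to\infty$ and then $C\to\infty$ transfers \eqref{balls}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c1}]
Number the $d$ half-edges at each node at random, and orient the edges at random. The edges from half-edge $i$ to half-edge $i'$ form a partial bijection. Complete these $r=d^2$ bijections uniformly, and label each port as real or not.

For the configuration model this gives a block model, with frequencies converging to some $p$. The configuration model is simple with probability bounded below, so $\alpha$ converges by Theorem~\ref{t2}.

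A set of regular graphs of relative size at least $e^{-Cn}$ consists mostly of graphs with $o(n)$ short cycles. It therefore gives a family with limit process $\mu_p$. By (P1) and (P2), $\Phi^*(\mu_p)=\lim\E\,\Phi(B_n(p))$. Finally, $\alpha$ is a uniform limit of positive multiples of tests, the constraints being imposed by penalties. Theorem~\ref{t3} gives the claim.
\end{proof}

\end{document}
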